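\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\APS}{\mathrm{APS}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Market prices and the core with subadditive valuations,\\ up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that indivisible items can always be divided among agents with subadditive valuations and arbitrary budgets, and priced at no more than the total budget, so that no agent can afford a bundle worth more than a constant times her own bundle plus one item. Such an allocation lies in the constant-factor core up to one item: no group of agents, of any size, can do much better with its share of the items. For equal budgets we find the allocation and the prices in expected polynomial time with demand queries. This yields one allocation that approximates both the core and Nash social welfare within a constant factor, and an efficient constant-factor algorithm for the maximin and anyprice shares.
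\end{abstract}

\section{Introduction}

A set $\cG$ of $m$ indivisible items has to be divided among a set $\cA$ of $n$ agents. Agent $i$ has a valuation $v_i:2^{\cG}\to\RR_{\ge0}$ and a budget $b_i>0$ of artificial money, which expresses her entitlement. Write $B=\sum_i b_i$ and $\nu_i=\max_{j\in\cG}v_i(\{j\})$. We look for an allocation $(A_i)_{i\in\cA}$ together with nonnegative item prices $p$, of total $p(\cG)\le B$, such that
\begin{equation}\label{eq:main}
v_i(S)\ \le\ \alpha\,\bigl(v_i(A_i)+\nu_i\bigr)\left(1+\frac{p(S)}{b_i}\right)
\qquad\text{for all } i\in\cA,\ S\subseteq\cG .
\end{equation}
In particular, no bundle that agent $i$ can afford is worth more than $2\alpha$ times her own bundle plus one item. An instance with one item and two agents shows that the term $\nu_i$ cannot be dropped.

Prices of this kind are the source of the fairness of Nash social welfare. With divisible goods and linear utilities, the allocation that maximizes the budget-weighted geometric mean of the utilities is a market equilibrium \cite{EG59}. Its prices certify that every individual, and every group, does at least as well as it could with its share of the goods \cite{Var74}. Approximating the objective loses this certificate. An allocation within a factor $2$ of the optimal geometric mean may leave an agent with a $2^{-n}$ fraction of her value.

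Dobzinski, Li, Rubinstein and Vondr\'ak \cite{DLRV24} approximated the Nash objective within a constant factor for all subadditive valuations. We show that, in the same generality, the prices can be recovered as well.

\subsection{Preliminaries}

\paragraph{Valuations.}
Throughout, $v_i(\emptyset)=0$, each $v_i$ is monotone, and each $v_i$ is \emph{subadditive}: $v_i(S\cup T)\le v_i(S)+v_i(T)$. An agent with $\nu_i=0$ satisfies \eqref{eq:main} trivially, so we ignore such agents when proving it. An allocation is a family of disjoint bundles; leftover items can be handed out arbitrarily.

\paragraph{Oracle access.}
A \emph{demand query} to $v_i$ specifies prices $p$ and returns a set maximizing $v_i(S)-p(S)$. We also use value queries, which demand queries can simulate \cite{BN09}. In statements about running time, values and budgets are rationals of polynomial bit length.

\paragraph{Shares, the core and Nash welfare.}
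For equal budgets, the \emph{maximin share} of agent $i$ is the largest $z$ such that $\cG$ splits into $n$ bundles, each worth at least $z$ to her \cite{Bud11}. Her \emph{anyprice share} $\APS_i$ is the largest $z$ such that some random bundle is always worth at least $z$ and contains each item with probability at most $1/n$ \cite{BEF21}. It is at least the maximin share.

The core extends this idea to groups. A coalition $\cC\subseteq\cA$, with budget $b(\cC)=\sum_{i\in\cC}b_i$, is entitled to any random bundles $(S_i)_{i\in\cC}$ such that
\begin{equation}\label{eq:share}
\sum_{i\in\cC}\Pr[j\in S_i]\le \frac{b(\cC)}{B}\qquad\text{for every } j\in\cG .
\end{equation}
These are the solutions of the Configuration LP for $\cC$ with proportionally reduced supply. An allocation is in the \emph{$\gamma$-core up to one item} if no coalition has such bundles with $\E[v_i(S_i)]>\gamma\,(v_i(A_i)+\nu_i)$ for all its members.

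The \emph{Nash social welfare} of an allocation is $(\prod_i v_i(A_i))^{1/n}$, and $\OPT$ denotes its maximum.

\subsection{Prior work}

Constant-factor approximations for Nash social welfare are known for additive valuations \cite{CG15,BKV18}, for submodular valuations (see \cite{GHLVV23}), and, with demand queries, for subadditive valuations \cite{DLRV24}. The last result builds on Feige's rounding of the Configuration LP \cite{Fei09}. It allows a small fraction of the agents to receive a very small fraction of their fractional value. Value queries alone do not suffice for subadditive valuations \cite{BBKS20}.

Guarantees for individuals have been harder to obtain. For subadditive valuations, the fraction of the maximin share known to be attainable rose from $\Omega(1/\log n)$ \cite{FH25} through $\Omega(1/(\log\log n)^2)$ \cite{SS25} and $\Omega(1/\log\log n)$ \cite{Fei25} to the recent $\Omega(1/\log^* n)$ of Li and Sun \cite{LS26}, who list a constant as open. For arbitrary entitlements, Feige and Grinberg \cite{FG25} guarantee about $\log\log m/\log m$ of the anyprice share.

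Guarantees for groups have been established for narrower classes. For additive valuations there are allocations with supporting prices \cite{BKV18} and allocations that are fair to all groups up to one item \cite{CFSV19}. In the model of public goods, approximate core outcomes exist for additive \cite{FMS18} and submodular \cite{MSWW22} utilities. We are not aware of an earlier constant-factor core guarantee for subadditive valuations.

\subsection{Our results and techniques}

\paragraph{Theorem.} (informal)
{\em For subadditive valuations and arbitrary budgets, \eqref{eq:main} can be satisfied with an absolute constant $\alpha$. For equal budgets, the allocation and prices can be computed in expected polynomial time with demand queries.}

\medskip
This has three consequences.
\begin{itemize}
\item The constant-factor core up to one item is nonempty for all budgets (Corollary~\ref{cor:core}).
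\item For equal budgets, a matching step removes the term $\nu_i$. We obtain one allocation that approximates Nash social welfare within a constant and, for every $\eps\in(0,1]$, has prices of total $(1+\eps)n$ at which no unit budget buys more than $O(1/\eps)$ times the agent's value (Theorem~\ref{thm:nsw}). This strengthens the main theorem of \cite{DLRV24}.
\item Every agent can be given a constant fraction of her anyprice share, and hence of her maximin share, in expected polynomial time (Theorem~\ref{thm:aps}).
\end{itemize}

There are three limitations. We do not claim that an agent can afford her own bundle, so the outcome is not a full market equilibrium. For unequal budgets, our polynomial-time guarantee has $O(\nu_i\log n)$ in place of $\nu_i$. Finally, the constants are large: below $10^6$ for existence and below $10^{12}$ for the algorithm.

Call an agent \emph{content at budget $\beta$} if \eqref{eq:main} holds for her with $\beta$ in place of $b_i$. Rounding a fractional market makes a typical agent content at her full budget, while an unlucky one is content only at a fraction $\theta_i$ of it. It is natural to serve the unlucky agents again. The difficulty is that a subadditive valuation can collapse when a tiny part of a bundle is removed, so these agents can ruin one another's new bundles.

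Our main observation is that being content at a small budget is itself a form of robustness. Any set of price at most $\theta_ib_i$ is worth only a constant times what agent $i$ already has, plus one item. She can therefore afford to lose such a set from her next bundle. We let the agents shop in order of increasing $\theta_i$, and we put a surcharge on each item once it is taken. The surcharges keep each agent's overlap with earlier shoppers within what she can afford to lose.

One such pass replaces $\theta_i$ by $\sqrt{\theta_i}$ and adds only $B$ to the total price. A second pass reaches $\theta_i=1$ and adds $\sum_i b_i/\sqrt{\theta_i}$. We thus need an initial rounding in which $\theta_i$ has a polynomial tail. To get one, each agent enters the fractional market several times, with geometrically decreasing budgets, and her cheaper bundles receive stronger protection against contention.

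The protection uses the recursive scores of MacRury et al.\ \cite{MNP26}, which implement the mirroring argument of \cite{FFGL13,CC23}. Our only change to their construction is to let different bidders mirror different numbers of copies of the competition. The square root gained in each pass is reminiscent of the repeated squaring in \cite{DKL20}.

\subsubsection*{From three allocations to one}

The initial rounding and the two passes produce three overlapping allocations. A lemma of Feige \cite{Fei25} merges them, but it relies on optimal play in a game and is not known to be efficient. For equal budgets we instead split the items at random into three classes and run one stage in each class. A union bound over the possible outcomes shows that prices which work inside a random class can be replaced by prices which work for all items.

\paragraph{Paper organization.}
Section~\ref{sec:main} proves existence, Section~\ref{sec:poly} gives the algorithm, and Section~\ref{sec:cons} derives the consequences. The appendices contain the ingredients that are close to earlier work: the fractional market, merging, rematching and concentration.

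\section{Supporting prices via scores and surcharges}\label{sec:main}

\begin{theorem}\label{thm:exist}
For any subadditive valuations and positive budgets, there are an allocation and prices with $p(\cG)\le B$ that satisfy \eqref{eq:main} with $\alpha=10^6$.
\end{theorem}

All stages of the proof maintain a certificate of the following form.

\begin{definition}
Let $G\subseteq\cG$, and let $u_i\ge0$ and $\beta_i>0$ for $i\in\cA$. Prices $p\in\RR_{\ge0}^G$ \emph{support $(u,\beta)$ on $G$} if
\[
v_i(S)\le u_i\left(1+\frac{p(S)}{\beta_i}\right)\qquad\text{for all } i\in\cA,\ S\subseteq G .
\]
Their \emph{cost} is $p(G)$.
\end{definition}

\paragraph{Algorithm outline.}
\begin{enumerate}
\item Compute a fractional market in which agent $i$ appears with the budgets $b_i,\ b_i/16,\ b_i/16^2,\dots$
\item Round it. This gives an allocation $(X_i)$ and a certificate with $\beta_i=16^{-r_i}b_i$, where $r_i$ is usually small.
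\item Run two surcharge passes. They give allocations $(Y_i)$ and $(Z_i)$, and raise $\beta_i$ first to $4^{-r_i}b_i$ and then to $b_i$.
\item Merge the three allocations.
\end{enumerate}
We describe the first three phases for an arbitrary ground set $G\subseteq\cG$, as Section~\ref{sec:poly} needs this.

\subsection{Shopping with a budget}

Demand queries approximately solve budgeted maximization \cite{BDO12}. We use the following form of this fact.

\begin{lemma}\label{lem:demand}
Given an agent $i$, prices $p$ on $G$ and a budget $\beta>0$, we can find in polynomial time a set $D\subseteq G$ with $p(D)\le\beta$ such that
\[
v_i(S)\le 4\bigl(v_i(D)+\nu_i\bigr)\bigl(1+p(S)/\beta\bigr)\qquad\text{for all } S\subseteq G .
\]
\end{lemma}

\begin{proof}
Let $\rho=\max_{S\subseteq G}v_i(S)/(1+p(S)/\beta)$, so $\rho\le m\nu_i$. For a number $w$, make a demand query at prices $wp/\beta$, with items outside $G$ priced above $\nu_i$. It finds a set $S\subseteq G$ with $v_i(S)\ge w(1+p(S)/\beta)$ if there is one. Try $w=2^t\nu_i$ for $t=0,\dots,\lceil\log_2m\rceil$. If every try fails, then $\rho<\nu_i$ and $D=\emptyset$ works. Otherwise the largest successful $w$ is at least $\rho/2$; let $S$ be its set.

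Scan the items of $S$, opening a new part whenever the next item would bring the current part above price $\beta$. Two consecutive parts cost more than $\beta$, so there are at most $1+2p(S)/\beta$ parts. By subadditivity, one part is worth at least $w/2\ge\rho/4$. If it costs at most $\beta$, return it. Otherwise it is a single item, so $\nu_i\ge\rho/4$ and we return $\emptyset$.
\end{proof}

\subsection{The fractional market}

A \emph{bidder} $x$ is a copy of an agent, whose $v_i$ and $\nu_i$ we write as $v_x$ and $\nu_x$, together with a budget $\beta_x>0$ and an integer \emph{weight} $M_x\ge1$. The next lemma is proved by multiplicative weights in Appendix~\ref{app:market}.

\begin{lemma}\label{lem:market}
Given a set of bidders, we can find, in time polynomial in the input size and $\sum_xM_x$, prices $p$ on $G$ with $p(G)\le16\sum_xM_x\beta_x$, numbers $z_x\ge0$, and explicit distributions of random sets $S_x\subseteq G$, such that:
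\begin{enumerate}
\item[(a)] $v_x(S_x)\ge z_x$ always;
\item[(b)] $\sum_xM_x\Pr[j\in S_x]\le\frac12$ for every item $j$;
\item[(c)] $v_x(S)\le4(z_x+\nu_x)(1+p(S)/\beta_x)$ for every bidder $x$ and every $S\subseteq G$.
\end{enumerate}
\end{lemma}

\subsection{Rounding by scores}

A bidder of weight $M_x$ reserves $M_x$ times more supply than she uses. In exchange, she rarely fails. The case of unit weights in the next lemma is the construction of \cite{MNP26}.

\begin{lemma}\label{lem:scores}
Given distributions satisfying (a) and (b), we can sample disjoint sets $W_x\subseteq G$, in expected time polynomial in the input size and $\sum_xM_x$, such that for every bidder $x$,
\[
\Pr\bigl[v_x(W_x)<z_x/2\bigr]\le\frac1{M_x+1}.
\]
\end{lemma}

\begin{proof}
Consider an infinite random tree with two kinds of nodes, \emph{markets} and \emph{bids}. The root is a market. Every market has one bid as a child for each bidder $x$. This bid carries an independent sample of $S_x$ and has $M_x$ markets as its children.

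The \emph{score} of a bid on item $j$ is the largest number of bids on a downward path that starts at this bid and all of whose sets contain $j$. It is $0$ if the bid's own set misses $j$. The \emph{profile} $H(j)$ of a market is the largest score of its children on $j$. Thus, on the items of its set, the score of a bid is one more than the largest profile of its child markets.

Fix $j$. By (b), the expected number of markets reached from the root through $\ell$ bids, all containing $j$, is at most $2^{-\ell}$. So all scores are finite almost surely. To compute the scores of the root's children, it suffices to expand the markets for which the sets on the path from the root have a common item. In expectation there are at most $m+1$ of these.

Let $W_x$ be the set of items on which the root's bid for $x$ has a positive score, strictly higher than that of every other bid at the root. These sets are disjoint.

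Fix $x$, put $M=M_x$, and condition on the set $S$ of her bid at the root. Let $H^1,\dots,H^M$ be the profiles of its child markets. Let $H^0$ be the profile that the root would have if her bid were replaced by an independent copy, subtree included. Then $H^0,\dots,H^M$ are independent and identically distributed. Define
\[
L^a=\{j\in S:\ H^a(j)>H^{a'}(j)\text{ for all }a'\ne a\},\qquad a=0,\dots,M .
\]
If $j\in S\setminus L^0$, her score $1+\max_{a\ge1}H^a(j)$ exceeds $H^0(j)$, which is at least every competing score. Hence $W_x\supseteq S\setminus L^0$.

The sets $L^a$ are disjoint, so any two of the sets $S\setminus L^a$ cover $S$. By subadditivity and (a), at most one of them is worth less than $z_x/2$. By symmetry, this happens for $a=0$ with probability at most $1/(M+1)$.
\end{proof}

We can now carry out the first two phases.

\begin{lemma}\label{lem:first}
In expected polynomial time we can find disjoint sets $X_i\subseteq G$, integers $r_i\ge0$ with
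\[
\sum_ib_i4^{r_i}\le4B,
\]
and prices of cost at most $256B$ that support $u_i=8(v_i(X_i)+\nu_i)$ and $\beta_i=16^{-r_i}b_i$ on $G$.
\end{lemma}

\begin{proof}
Let $h=\lceil\log_8n\rceil$. For each agent $i$ and each $r=0,\dots,h$, create a bidder $(i,r)$ with budget $16^{-r}b_i$ and weight $8^{r+1}$. The total weight is polynomial in $n$, and $\sum_xM_x\beta_x\le16B$. Lemma~\ref{lem:market} gives prices of cost at most $256B$. Round its distributions by Lemma~\ref{lem:scores}.

Let $r_i$ be the least $r$ with $v_i(W_{i,r})\ge z_{i,r}/2$, or $h+1$ if there is none. For $1\le r\le h+1$, the event $r_i\ge r$ requires bidder $(i,r-1)$ to fail. So $\Pr[r_i\ge r]\le8^{-r}$, and
\[
\E[4^{r_i}]\le\sum_{r\ge0}4^r8^{-r}=2 .
\]
By Markov's inequality, $\sum_ib_i4^{r_i}\le4B$ with probability at least $1/2$. Some $r_i$ equals $h+1$ with probability at most $n8^{-h-1}\le1/8$. We repeat the rounding until the first event holds and the second does not, and set $X_i=W_{i,r_i}$. Since $z_{i,r_i}\le2v_i(X_i)$, property (c) for bidder $(i,r_i)$ gives the certificate.
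\end{proof}

\subsection{Surcharge passes}

The following lemma is the central step. It raises the budget at which each agent is content by a factor $\gamma_i$, and it never fails.

\begin{lemma}\label{lem:pass}
Suppose that $p$ supports $(u,\beta)$ on $G$, and let $\gamma_i\ge1$ for $i\in\cA$. In polynomial time we can find disjoint sets $Y_i\subseteq G$ and prices of cost at most
\[
p(G)+\sum_i\gamma_i^2\beta_i
\]
that support $u_i'=4\bigl(v_i(Y_i)+2u_i+\nu_i\bigr)$ and $\beta_i'=\gamma_i\beta_i$ on $G$.
\end{lemma}

\begin{proof}
We maintain current prices $q$, initially $p$, and a set $U$ of taken items, initially empty. The agents act in order of nonincreasing $\gamma_i$. On the turn of agent $i$:
\begin{enumerate}
\item Find a set $D_i$ by Lemma~\ref{lem:demand}, with prices $q$ and budget $\gamma_i\beta_i$. It may contain taken items.
\item Give her $Y_i=D_i\setminus U$.
\item Set $q_j=(1+\gamma_i)p_j$ for all $j\in Y_i$, and add $Y_i$ to $U$.
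\end{enumerate}
The sets $Y_i$ are disjoint. This turn raises the cost by $\gamma_ip(Y_i)\le\gamma_i^2\beta_i$, because $p(Y_i)\le\gamma_i\beta_i$.

Consider $q$ and $U$ at the start of her turn. Each $j\in U$ was taken by an agent $i'$ with $\gamma_{i'}\ge\gamma_i$, so $q_j\ge\gamma_ip_j$. Hence
\[
p(D_i\cap U)\le q(D_i)/\gamma_i\le\beta_i .
\]
The old certificate now gives $v_i(D_i\cap U)\le2u_i$, and subadditivity gives $v_i(D_i)\le v_i(Y_i)+2u_i$. By Lemma~\ref{lem:demand},
\[
v_i(S)\le4\bigl(v_i(Y_i)+2u_i+\nu_i\bigr)\left(1+\frac{q(S)}{\gamma_i\beta_i}\right)\qquad\text{for all }S\subseteq G .
\]
Prices only rise, so this inequality also holds for the final $q$.
\end{proof}

\subsection{Merging and finishing the proof}

The last ingredient is due to Feige \cite{Fei25}. A proof is included in Appendix~\ref{app:merge}.

\begin{lemma}\label{lem:merge}
If every item lies in at most two of the sets $(T_i)_{i\in\cA}$, then there are disjoint sets $A_i\subseteq T_i$ with $v_i(A_i)\ge\frac12(v_i(T_i)-\nu_i)$ for every $i$.
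\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Apply Lemma~\ref{lem:first} with $G=\cG$, and then apply Lemma~\ref{lem:pass} twice with $\gamma_i=4^{r_i}$.

The first pass gives an allocation $(Y_i)$, raises $\beta_i$ from $16^{-r_i}b_i$ to $4^{-r_i}b_i$, and adds at most $\sum_ib_i=B$ to the cost. The second gives an allocation $(Z_i)$, raises $\beta_i$ to $b_i$, and adds at most $\sum_ib_i4^{r_i}\le4B$. We obtain prices $q$ of cost at most $261B$ that support $(u,b)$, where
\[
u_i=512\,v_i(X_i)+32\,v_i(Y_i)+4\,v_i(Z_i)+548\,\nu_i .
\]

Apply Lemma~\ref{lem:merge} to the sets $X_i\cup Y_i$ to get an allocation $(A_i')$. Apply it again to the sets $A_i'\cup Z_i$ to get an allocation $(A_i)$. Each of $v_i(X_i),v_i(Y_i),v_i(Z_i)$ is at most $4v_i(A_i)+3\nu_i$, so $u_i\le2192\,(v_i(A_i)+\nu_i)$. The prices $p=q/261$ satisfy \eqref{eq:main} with $\alpha=261\cdot2192<10^6$.
\end{proof}

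Only the merging is inefficient. We may instead choose one of the three allocations at random, independently for each item, and give the item to its owner there. By Lemma~\ref{lem:conc} below, with probability at least $1/2$ every agent whose best bundle is worth at least $12\nu_i\log_2(5n)$ keeps $1/18$ of its value. This gives an expected polynomial-time algorithm for arbitrary budgets, with $O(\nu_i\log n)$ in place of $\nu_i$ in \eqref{eq:main}.

\section{Polynomial time for equal budgets}\label{sec:poly}

\begin{theorem}\label{thm:poly}
Let $b_i=1$ for all $i$. In expected polynomial time, using demand queries, we can compute an allocation and prices with $p(\cG)\le n$ that satisfy \eqref{eq:main} with $\alpha=10^{12}$.
\end{theorem}

We use the following consequence of the concentration inequalities of Talagrand and Schechtman, derived in Appendix~\ref{app:conc}.

\begin{lemma}\label{lem:conc}
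Let $f$ be a monotone subadditive function with $f(\emptyset)=0$ and $f(\{j\})\le\nu$ for all $j\in\cG$, where $\nu>0$. If $R$ contains each item independently with probability $1/3$, then
\[
\Pr\bigl[f(R)\le f(\cG)/18\bigr]\le\sqrt6\cdot2^{-f(\cG)/(12\nu)} .
\]
\end{lemma}

For an individual agent, this bound may be no better than a constant. We will apply it to a dual solution that involves all agents at once. It then gives a probability exponentially small in $n$, which is enough for a union bound over the possible certificates.

\begin{lemma}[transfer]\label{lem:transfer}
Let $R$ contain each item independently with probability $1/3$. With probability at least $0.9$, the following holds simultaneously for all $(u,\beta)$ with $u_i\ge300\nu_i$ and $\beta_i=2^{-s_i}$, where the $s_i$ are nonnegative integers with $\sum_is_i\le4n$.

If $(u,\beta)$ is supported on $R$ at cost at most $P$, where $n\le P\le300n$, then $(36u,\beta)$ is supported on $\cG$ at cost at most $P+16n$.
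\end{lemma}

\begin{proof}
We first fix a baseline that does not depend on $R$. Apply Lemma~\ref{lem:market} on $\cG$ with one bidder per agent, of weight and budget $1$. It gives random sets $S_i$ and prices $p^0$ of cost at most $16n$. Let $f_i(G)=\E[v_i(S_i\cap G)]$ and $V_i=f_i(\cG)+\nu_i$. Then
\begin{equation}\label{eq:base}
v_i(S)\le4V_i\bigl(1+p^0(S)\bigr)\qquad\text{for all }S\subseteq\cG .
\end{equation}

\emph{First event.} Put $g_i=\log_2\bigl(V_i/(f_i(R)+\nu_i)\bigr)\ge0$ and $a=f_i(\cG)/\nu_i$. Always $g_i\le\log_2(1+a)$, and $g_i\le\log_218$ if $f_i(R)>f_i(\cG)/18$. So Lemma~\ref{lem:conc} gives
\[
\E[g_i]\le\log_218+\sqrt6\cdot2^{-a/12}\log_2(1+a)\le10 .
\]
Hence $\sum_ig_i\le200n$ with probability at least $0.95$.

\emph{Second event.} A \emph{pattern} is a set $I\subseteq\cA$ together with nonnegative integers $(t_i,s_i)_{i\in I}$ such that $\sum_{i\in I}(t_i+s_i)\le440n$ and $\hat u_i:=2^{-t_i}V_i\ge300\nu_i$ for all $i\in I$. There are at most $2^n\binom{442n}{2n}\le2^{443n}$ patterns.

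For a pattern, let $\beta_i=2^{-s_i}$, and let $D$ be the least cost of supporting $(18\hat u,\beta)$ on $\cG$ for the agents in $I$. By LP duality,
\[
D=\max\Bigl\{\sum_{i\in I,\,S}y_{i,S}\,\beta_i\Bigl(\frac{v_i(S)}{18\hat u_i}-1\Bigr):\ y\ge0,\ \sum_{i\in I,\,S\ni j}y_{i,S}\le1\ \text{ for all }j\Bigr\}.
\]
Fix an optimal $y$ for each pattern, and define
\[
f(G)=\sum_{i,S}y_{i,S}\,\beta_i\,\frac{v_i(S\cap G)}{\hat u_i},\qquad Y=\sum_{i,S}y_{i,S}\,\beta_i .
\]
The function $f$ is monotone and subadditive, and $f(\cG)=18(D+Y)$. Its value on a single item is at most $1/300$, since $\beta_i\le1$ and $\hat u_i\ge300\nu_i$. If $D>n$, Lemma~\ref{lem:conc} shows that
\begin{equation}\label{eq:good}
f(R)>D+Y
\end{equation}
except with probability $\sqrt6\cdot2^{-450n}$. So, with probability at least $0.98$, \eqref{eq:good} holds for every pattern with $D>n$.

\emph{Conclusion.} Assume both events, and let $p$ support $(u,\beta)$ on $R$ at cost at most $P$. Let $I=\{i:u_i<V_i\}$ and $t_i=\lfloor\log_2(V_i/u_i)\rfloor$ for $i\in I$. Then $u_i\le\hat u_i<2u_i$.

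We check that this is a pattern. Write $c_i=\E[p(S_i\cap R)]$, the expectation being over $S_i$. Property (b) of Lemma~\ref{lem:market} gives $\sum_ic_i\le150n$. Applying the certificate to $S_i\cap R$ gives
\[
f_i(R)+\nu_i\le u_i(1+c_i/\beta_i)+u_i\le2u_i(1+c_i)/\beta_i .
\]
Therefore $t_i\le g_i+1+s_i+\log_2(1+c_i)$. As $\log_2(1+c)\le1.5c$ for $c\ge0$,
\[
\sum_{i\in I}(t_i+s_i)\le200n+n+8n+225n\le440n .
\]

For this pattern, the certificate also gives
\[
f(R)\le\sum_{i,S}y_{i,S}\bigl(\beta_i+p(S\cap R)\bigr)\le Y+P .
\]
Comparing with \eqref{eq:good}, either $D\le n$ or $D<P$. In both cases $D\le P$. So prices of cost at most $P$ support $(36u,\beta)$ on $\cG$ for the agents in $I$. Adding $p^0$ takes care of the other agents, by \eqref{eq:base} and $\beta_i\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
To \emph{lift} a certificate $(u,\beta)$, replace each $u_i$ by $36\max\{u_i,300\nu_i\}$ and compute the cheapest prices that support the new pair on $\cG$. This is a linear program in $m$ variables. Demand queries separate its constraints, so the ellipsoid method solves it in polynomial time.

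Assign each item independently and uniformly to one of three classes $R_1,R_2,R_3$, and proceed as follows.
\begin{enumerate}
\item Apply Lemma~\ref{lem:first} on $R_1$ to get $(X_i)$ and $(r_i)$. Lift the certificate.
\item Restrict the prices to $R_2$ and apply Lemma~\ref{lem:pass} there, with $\gamma_i=4^{r_i}$, to get $(Y_i)$. Lift the certificate.
\item Do the same on $R_3$ to get $(Z_i)$. Lift the certificate.
\end{enumerate}
The bundles $A_i=X_i\cup Y_i\cup Z_i$ are disjoint, and the final budgets are $\beta_i=1$.

With probability at least $0.7$, the conclusion of Lemma~\ref{lem:transfer} holds for all three classes. Its hypothesis on $\beta$ is met at each lift, because $\log_2(1/\beta_i)\le4r_i\le4^{r_i}$ and $\sum_i4^{r_i}\le4n$. The successive costs are then at most $256n$, $272n$, $273n$, $289n$, $293n$ and $309n$. If the final cost exceeds $309n$, we start again.

Let $a_i=v_i(A_i)+\nu_i$. After the three lifts, $u_i$ is at most $10800\,a_i$, then $3.2\cdot10^6a_i$, and finally $10^9a_i$. Dividing the prices by $309$ proves the theorem.
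\end{proof}

\section{The core, Nash welfare and fair shares}\label{sec:cons}

\begin{corollary}\label{cor:core}
Suppose that $(A_i)$ and $p$ satisfy \eqref{eq:main} with $p(\cG)\le B$. Then for every coalition $\cC$ and all random bundles satisfying \eqref{eq:share},
\[
\sum_{i\in\cC}b_i\,\frac{\E[v_i(S_i)]}{v_i(A_i)+\nu_i}\le2\alpha\,b(\cC).
\]
In particular, $(A_i)$ is in the $2\alpha$-core up to one item.
\end{corollary}

\begin{proof}
By \eqref{eq:main}, the sum is at most $\alpha\sum_{i\in\cC}(b_i+\E[p(S_i)])$. By \eqref{eq:share}, $\sum_{i\in\cC}\E[p(S_i)]\le b(\cC)$.
\end{proof}

Taking $\cC=\cA$ and using the weighted AM--GM inequality, we see that $\prod_i(v_i(A_i)+\nu_i)^{b_i/B}$ is at least a $1/(2\alpha)$ fraction of the optimal weighted Nash welfare.

In the rest of this section the budgets are equal, and $\alpha$ is the constant of Theorem~\ref{thm:poly}. We remove the term $\nu_i$ by the matching and rematching steps of \cite{GHLVV23,DLRV24}.

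\begin{theorem}\label{thm:nsw}
In expected polynomial time, using demand queries, we can compute an allocation $(A_i)$ with both of the following properties.
\begin{enumerate}
\item Its Nash social welfare is at least $\OPT/(1+4\alpha)$.
\item For every $\eps\in(0,1]$ there are prices $q$ of total at most $(1+\eps)n$ such that $q(S)\le1$ implies $v_i(S)\le(6\alpha/\eps)\,v_i(A_i)$ for every agent $i$.
\end{enumerate}
\end{theorem}

By the second property, no coalition $\cC$ can use a $|\cC|/((1+\eps)n)$ fraction of every item to guarantee each member more than $6\alpha/\eps$ times her value. Each such bundle would cost more than $1$, while the coalition's supply costs at most $|\cC|$.

\begin{proof}
Add worthless items if necessary so that $m\ge n$. Compute a matching $\tau:\cA\to\cG$ that has as many positive values as possible and, subject to this, maximizes their product. Let $\cH=\tau(\cA)$ and $\cG'=\cG\setminus\cH$. Let $\nu_i'$ be the largest value of an item of $\cG'$ to agent $i$, or $0$ if $\cG'$ is empty. The choice of $\tau$ implies $\nu_i'\le v_i(\tau(i))$.

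Apply Theorem~\ref{thm:poly} on $\cG'$. It gives bundles $T_i$, of values $w_i=v_i(T_i)$, and prices $p$. Call a bijection $\sigma:\cA\to\cH$ \emph{admissible} if $\max\{w_i,v_i(\sigma(i))\}\ge\nu_i'$ for all $i$; for example, $\tau$ is admissible. Use weighted bipartite matching to find an admissible $\sigma$ that maximizes $\prod_i\max\{w_i,v_i(\sigma(i))\}$. Output $A_i=T_i\cup\{\sigma(i)\}$.

For the second property, let $q=1+\eps/2$ on $\cH$ and $q=\eps p/2$ on $\cG'$. If $q(S)\le1$, then $S\subseteq\cG'$ and $p(S)\le2/\eps$. Hence
\[
v_i(S)\le\alpha(w_i+\nu_i')(1+2/\eps)\le(6\alpha/\eps)\,v_i(A_i).
\]

For the first property, assume $\OPT>0$ and let $(O_i)$ be an optimal allocation. Choose a bijection $\pi:\cA\to\cH$ such that $\pi(i)$ is a most valuable item of $O_i\cap\cH$ whenever this set is nonempty. With $U_i=\max\{w_i,\nu_i',v_i(\pi(i))\}$, subadditivity and \eqref{eq:main} give
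\[
v_i(O_i)\le U_i\Bigl(|O_i\cap\cH|+2\alpha\bigl(1+p(O_i\cap\cG')\bigr)\Bigr).
\]
The factor multiplying $U_i$ has average at most $1+4\alpha$ over the agents. By AM--GM, $(\prod_iU_i)^{1/n}\ge\OPT/(1+4\alpha)$. Finally, Lemma~\ref{lem:rematch} in Appendix~\ref{app:rematch} and the choice of $\sigma$ give $\prod_iv_i(A_i)\ge\prod_iU_i$.
\end{proof}

\begin{theorem}\label{thm:aps}
In expected polynomial time, using demand queries, we can compute an allocation in which every agent $i$ receives value at least $\APS_i/(4\alpha)$.
\end{theorem}

\begin{proof}
If there are no items, there is nothing to do. Otherwise compute $(A_i)$ and $p$ by Theorem~\ref{thm:poly}. The random bundle defining $\APS_i$ has expected price at most $1$, so $\APS_i\le2\alpha(v_i(A_i)+\nu_i)$. If $v_i(A_i)\ge\nu_i$ for all $i$, we output $(A_i)$.

Otherwise some agent $i$ has $\APS_i\le4\alpha\nu_i$. We give her a most valuable item $j$ and recurse on the other $n-1$ agents and the other items. No remaining agent's anyprice share decreases. Indeed, her random bundle avoids $j$ with probability at least $1-1/n$, and conditioned on this it contains each item with probability at most $1/(n-1)$.
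\end{proof}

\appendix

\section{Computing the fractional market}\label{app:market}

We use the multiplicative weights method \cite{AHK12}.

\begin{proof}[Proof of Lemma~\ref{lem:market}]
Assume $G\ne\emptyset$. Let $\Gamma=\sum_xM_x\beta_x$ and $\Lambda=\sum_xM_x$, and let $T$ be the least positive even integer with $T\ge32\Lambda\ln m$. Start with a weight $\omega_j=1$ for each $j\in G$.

In round $t=1,\dots,T$, post prices $p^t$ proportional to the weights, with $p^t(G)=8\Gamma$. Each bidder $x$ picks a set $D_x^t$ by Lemma~\ref{lem:demand}. Let $\ell_j^t=\sum_{x:\,j\in D_x^t}M_x$, which is at most $\Lambda$, and multiply $\omega_j$ by $1+\ell_j^t/\Lambda$.

The budgets imply $\sum_jp_j^t\ell_j^t\le\Gamma$, so each round multiplies the total weight by at most $1+1/(8\Lambda)$. Using $1+y\ge2^y$ for $y\in[0,1]$, we get for every item $j$
\[
2^{\sum_t\ell_j^t/\Lambda}\le m\,e^{T/(8\Lambda)},
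\qquad\text{and so}\qquad
\frac1T\sum_t\ell_j^t\le\frac{1/8+1/32}{\ln2}<\frac14 .
\]

For each bidder $x$, sort the rounds by $v_x(D_x^t)$. Let $S_x=D_x^t$ for a uniformly random $t$ in the better half, and let $z_x$ be the least value in that half. Then (a) holds. Keeping half of the rounds at most doubles each marginal, which gives (b).

Let $p=\frac2T\sum_tp^t$, so $p(G)=16\Gamma$. In each round $t$ of the worse half for $x$, Lemma~\ref{lem:demand} gives $v_x(S)\le4(z_x+\nu_x)(1+p^t(S)/\beta_x)$. Averaging over these $T/2$ rounds gives (c).
\end{proof}

\section{Merging two allocations}\label{app:merge}

The argument follows Feige \cite{Fei25}.

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Consider one agent, with valuation $v$ and largest item value $\nu$. She owns a set $P$, and a disjoint set $F$ is free. She and an opponent alternate: she takes a free item, and the opponent removes a free item or passes. Let $a(P,F)$ and $a'(P,F)$ be the values she can guarantee when she, respectively the opponent, moves next. Both equal $v(P)$ if $F=\emptyset$, and otherwise
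\[
a(P,F)=\max_{j\in F}a'(P+j,F-j),\qquad
a'(P,F)=\min\Bigl\{a(P,F),\ \min_{j\in F}a(P,F-j)\Bigr\}.
\]
Both are at least $v(P)$. We claim that
\[
T\subseteq P\cup P'\cup(F\cap F')\quad\Longrightarrow\quad a(P,F)+a'(P',F')\ge v(T).
\]

We use induction on $|F|+|F'|$. If $F\cap F'=\emptyset$, the claim follows from subadditivity. Otherwise write $a'(P',F')=a(P',F'')$, where $F''$ is $F'$ with at most one item removed. Let $j$ be the removed item if there is one and it lies in $F$; otherwise let $j$ be any item of $F\cap F'$. Then $a(P,F)\ge a'(P+j,F-j)$, and $T\subseteq P'\cup(P+j)\cup(F''\cap(F-j))$. The induction hypothesis, with the two positions exchanged, proves the claim.

Since $a\ge a'$, the claim gives $a(P,F)\ge v(P\cup F)/2$. Removing one item lowers $v(P\cup F)$ by at most $\nu$, so $a'(P,F)\ge(v(P\cup F)-\nu)/2$.

Now let each agent $i$ own the items that lie only in $T_i$, and call her other items of $T_i$ free. While a free item remains, some agent takes one of her free items according to her optimal strategy, and the other agent sharing that item loses it. The loser moves next if she still has a free item. Otherwise any agent with a free item moves.

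Each loss is followed at once by a move of the loser, unless she has no free items left. So every agent sees a legal play of her game in which the opponent starts. She ends with value at least $(v_i(T_i)-\nu_i)/2$.
\end{proof}

\section{Rematching}\label{app:rematch}

This is the rematching lemma of \cite{DLRV24}, with the additional observation that the matching it produces is admissible. We use the notation of the proof of Theorem~\ref{thm:nsw}. Since $\OPT>0$, all the values $v_i(\tau(i))$ are positive.

\begin{lemma}\label{lem:rematch}
There is an admissible bijection $\rho:\cA\to\cH$ with $\prod_i\max\{w_i,v_i(\rho(i))\}\ge\prod_iU_i$.
\end{lemma}

\begin{proof}
Let $N_0$ be the set of agents with $U_i=w_i$. Among the others, let $N_1$ contain those with $U_i=v_i(\pi(i))$, and let $N_2$ contain the rest, for whom $U_i=\nu_i'>0$.

From each $i_0\in N_2$, grow a path $i_0,i_1,\dots,i_r$, where $i_{t+1}$ is the agent of $N_1$ with $\pi(i_{t+1})=\tau(i_t)$, for as long as such an agent exists. Since $\tau$ and $\pi$ are injective, these paths are finite and disjoint.

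Let $\rho=\tau$ on the paths and $\rho=\pi$ on the rest of $N_1$. Because the paths are maximal, no item is used twice. Give the leftover items of $\cH$ to the agents of $N_0$. The result is admissible: $v_i(\tau(i))\ge\nu_i'$ for all agents, $v_i(\pi(i))\ge\nu_i'$ on $N_1$, and $w_i\ge\nu_i'$ on $N_0$.

Every agent off the paths has $\max\{w_i,v_i(\rho(i))\}\ge U_i$. For a single path, we could modify $\tau$ by giving $i_0$ her best item of $\cG'$ and giving each later $i_t$ the item $\pi(i_t)=\tau(i_{t-1})$. The optimality of $\tau$ therefore implies $\prod_tv_{i_t}(\tau(i_t))\ge\prod_tU_{i_t}$. Multiplying these inequalities proves the lemma.
\end{proof}

\section{Concentration}\label{app:conc}

The next statement follows from Talagrand's $q$-point control inequality \cite{Tal95}. It is due to Schechtman \cite{Sch03}, and is the case $q=2$ of the version stated in \cite{DLRV24}.

\begin{theorem}\label{thm:schechtman}
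Let $f$ be a nonnegative monotone subadditive function whose singleton values are at most $1$, and let $R$ contain the items independently. For every real $a>0$ and integer $k\ge1$,
\[
\Pr[f(R)\ge3a+k]\cdot\Pr[f(R)\le a]^2\le2^{-k}.
\]
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Scale so that $\nu=1$, and write $F=f(\cG)$. If $F<6$, the bound exceeds $1$, so assume $F\ge6$. In a uniformly random partition of $\cG$ into three classes, some class is worth at least $F/3$. By symmetry, $\Pr[f(R)\ge F/3]\ge1/3$.

Apply Theorem~\ref{thm:schechtman} with $a=F/18$ and $k=\lf\lfloor F/6\rfloor$, so that $3a+k\le F/3$. It gives $\Pr[f(R)\le F/18]^2\le3\cdot2^{-k}\le6\cdot2^{-F/6}$.
\end{proof}

\end{document}
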